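\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmax}{\otimes_{\max}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
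\DeclareMathOperator{\dil}{dil}
\title[Sharp failure of the local lifting property]
{Sharp failure of the local lifting property for
\texorpdfstring{\(C^*(\F_2\times\F_2)\)}{C*(F2 x F2)}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For \(k,m\ge2\), we determine all positive definite functions on
\(\F_k\times\F_m\) whose multiplier on the full group \(C^*\)-algebra is
locally liftable. They are the sums of a function tempered on the first
factor and a function tempered on the second. The case of the constant
function is the recent theorem of Roydor and Ioana that this algebra fails
the local lifting property. We also find the optimal constants in this
failure. In particular, the operator system spanned by the generators of
\(\F_2\times\F_2\) is at completely bounded distance exactly \(8-4\sqrt3\)
from the subspaces of \(C^*(\F_\infty)\). These results follow from the
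construction of almost commuting unitary matrices which satisfy an optimal
form of Fell's absorption principle.
\end{abstract}

\maketitle

\section{Introduction}
Kirchberg's \emph{local lifting property} (LLP) \cite{Kir93} asks that
unital completely positive (u.c.p.) maps into quotient \(C^*\)-algebras
have u.c.p.\ lifts on all finite-dimensional operator systems. The
\emph{lifting property} (LP) asks for global lifts. Full \(C^*\)-algebras
of countable free groups have the LP \cite{Kir94}.

Answering a question of Ozawa \cite{Oz04,Oz13}, Roydor
\cite[Theorem~A]{Roy1} and Ioana \cite{Io26} independently proved that
\(C^*(\F_k\times\F_m)\) fails the LLP when \(k,m\ge2\); see also
\cite{Ma}. Roydor then deduced that no \(C^*\)-tensor product of two
separable unital nonnuclear \(C^*\)-algebras has the LLP
\cite[Theorem~D]{Roy3}. These theorems say that an identity map cannot be
lifted. They do not say which maps can be lifted, or how close to the
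identity such maps come. We answer the first question for multipliers of
\(C^*(\F_k\times\F_m)\), and the second on its generators.

Throughout, \(k,m\ge2\) are integers, \(\Gamma=\F_k\) and \(\Gamma'=\F_m\)
have free generating sets \(\Sigma\) and \(\Sigma'\), and
\(G=\Gamma\times\Gamma'\). Let \(q:C^*(\Gamma*\Gamma')\to C^*(G)\) be the
quotient map. A u.c.p.\ map \(\Theta:C^*(G)\to C^*(G)\) is \emph{liftable}
if \(\Theta=q\Psi\) for a u.c.p.\ map \(\Psi\), and \emph{locally liftable}
if this holds on each finite-dimensional operator system. Thus \(C^*(G)\)
has the LLP exactly when its identity map is locally liftable. A positive
definite function \(\varphi\) on \(G\) with \(\varphi(e)=1\) defines the
u.c.p.\ multiplier \(\Theta_\varphi(g)=\varphi(g)g\). We call a
representation or a positive definite function \emph{tempered} if it
extends continuously to the reduced \(C^*\)-algebra.

\begin{maintheorem}\label{thm:main}
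For a positive definite function \(\varphi\) on \(\F_k\times\F_m\) with
\(\varphi(e)=1\), the following are equivalent.
\begin{enumerate}
\item[(i)] \(\Theta_\varphi\) is liftable.
\item[(ii)] \(\Theta_\varphi\) is locally liftable.
\item[(iii)] \(\varphi=\varphi_1+\varphi_2\), where \(\varphi_1,\varphi_2\)
are positive definite, possibly zero, and the restrictions
\(\varphi_1|_{\Gamma}\) and \(\varphi_2|_{\Gamma'}\) are tempered.
\end{enumerate}
\end{maintheorem}

Taking \(\varphi=1\) recovers the theorem of Roydor and Ioana, which we do
not use. A product \(\varphi(g,g')=\psi(g)\psi'(g')\) satisfies (iii) if
and only if \(\psi\) or \(\psi'\) is tempered. For example, by
\cite{Haa}, the multiplier of \(r^{|g|+|g'|}\) on \(\F_2\times\F_2\), where
\(0<r\le1\), is locally liftable if and only if \(r\le1/\sqrt3\).

We turn to the matrix formulation of \cite[Lemma~5]{Oz13}. For a family
\(U=(U_s)_{s\in\Sigma\cup\Sigma'}\) of unitaries on a finite-dimensional
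Hilbert space \(H\), put
\[
 \dil(U)=\inf_\pi\ \max_{s\in\Sigma\cup\Sigma'}\|P_H\pi(s)|_H-U_s\|,
\]
where \(\pi\) ranges over the unitary representations of \(G\) on Hilbert
spaces containing \(H\). Let \(\kappa(\eps)\) be the supremum of
\(\dil(U)\) over all such \(H\) and \(U\) with
\(\|[U_s,U_{s'}]\|\le\eps\) for \(s\in\Sigma\), \(s'\in\Sigma'\). By
\cite[Corollary~B]{Roy1}, \(\kappa(\eps)\) stays above an unspecified
positive constant. Set
\[
 \rho_k=\frac{\sqrt{2k-1}}{k},\qquad
 \kappa_{k,m}=\frac{(1-\rho_k)(1-\rho_m)}{2-\rho_k-\rho_m}.
\]

\begin{maintheorem}\label{thm:kappa}
We have \(\lim_{\eps\to0}\kappa(\eps)=\kappa_{k,m}\). This constant is
\((2-\sqrt3)/4\) for \(k=m=2\), and it tends to \(1/2\) as \(k,m\to\infty\).
\end{maintheorem}

For a finite-dimensional operator space \(E\), let \(d_f(E)\) be the
infimum of \(\|j\|_{\mathrm{cb}}\|j^{-1}\|_{\mathrm{cb}}\) over the linear
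isomorphisms \(j\) from \(E\) onto subspaces of \(C^*(\F_\infty)\). A
\(C^*\)-algebra \emph{locally embeds into \(C^*(\F_\infty)\)} if
\(d_f(E)=1\) for all its finite-dimensional subspaces. Roydor proved that
\(C^*(G)\) does not \cite[Theorem~C]{Roy1}. For the operator system
\(S\subset C^*(G)\) generated by \(\Sigma\cup\Sigma'\), he also reports, at
the end of \cite{Roy1}, that \(d_f(S)<1.072\) when \(k=m=2\). We compute
\(d_f(S)\), and we extend his theorem to the completions
\(C^*_{\ell_p}(G)\) of Brown and Guentner \cite{BG}. These run from the
reduced algebra, at \(p=2\), to the full algebra, at \(p=\infty\).

\begin{maintheorem}\label{thm:local}
We have \(d_f(S)=(1-\kappa_{k,m})^{-1}\). For \(k=m=2\), this is
\(8-4\sqrt3=1.0717\ldots\) Moreover, \(C^*_{\ell_p}(G)\) does not locally
embed into \(C^*(\F_\infty)\) for any \(p>2\).
\end{maintheorem}

The range of \(p\) is optimal, because \(C^*_r(G)\) is exact.

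An \emph{asymptotic representation} of \(G\) will mean a sequence of
unitary representations \(\sigma_n\) of \(\Gamma*\Gamma'\), on nonzero
finite-dimensional spaces \(H_n\), such that
\(\|[\sigma_n(s),\sigma_n(s')]\|\to0\) for \(s\in\Sigma\),
\(s'\in\Sigma'\). For \(g=(g_1,g_2)\in G\), write
\(\sigma_n(g)=\sigma_n(g_1g_2)\). For \(a=\sum a_gg\in\C[G]\), define
\begin{align*}
 \|a\|_{\sigma_n}&=\Bigl\|\sum_g a_g\,g\otimes\overline{\sigma_n(g)}
     \Bigr\|_{C^*(G)\otimes\B(\overline{H_n})},\\
 \|a\|_0&=\sup\{\|\pi(a)\|:\ \pi|_\Gamma\text{ or }\pi|_{\Gamma'}
     \text{ is tempered}\},
\end{align*}
where \(\pi\) is a unitary representation of \(G\). If \(\sigma_n\) were a
true representation of \(G\), then \(\|a\|_{\sigma_n}\) would be the norm
of \(a\) in \(C^*(G)\). All the results above come from the following
theorem.

\begin{maintheorem}\label{thm:absorption}
Every asymptotic representation satisfies
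\(\liminf_n\|a\|_{\sigma_n}\ge\|a\|_0\) for all \(a\in\C[G]\). There is an
asymptotic representation such that
\begin{equation}\label{eq:absorption}
 \lim_{n\to\infty}\|a\|_{\sigma_n}=\|a\|_0\qquad(a\in\C[G]),
\end{equation}
and such that, for each \(g\ne e\), \(\sigma_n(g)\) has trace zero for all
large \(n\).
\end{maintheorem}

To compare this with \cite[Theorem~D]{Roy1}, let \(c_n\) be the largest
constant for which
\[
 \sum_{s\in\Sigma\cup\Sigma'}\|\pi(s)T-T\sigma_n(s)\|_{\mathrm{HS}}^2
 \ge c_n\|T\|_{\mathrm{HS}}^2
\]
holds for all \(\pi:G\to\mathcal U(K)\) and \(T\in\B(H_n,K)\). Roydor
obtains \(\inf_nc_n>0\) for \(k=m=3\). We have
\(c_n=2(k+m)-\|\sum_s(s+s^{-1})\|_{\sigma_n}\), so \eqref{eq:absorption}
and Kesten's theorem \cite{Kes} give
\(c_n\to(\sqrt{2\min(k,m)-1}-1)^2\). No asymptotic representation has a
larger limit.

The proof has three parts. In Section~\ref{sec:reflections} we construct
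two almost commuting families of reflections which cannot be reproduced,
on any vector, by two commuting algebras. This remains true when the two
algebras share a matrix algebra of fixed size, and that allows us to use
many copies at once. In Section~\ref{sec:smooth} we exhibit generators of
the kernel \(J\) of \(C^*(\Gamma)\to C^*_r(\Gamma)\). In
Section~\ref{sec:recover} we perturb a permutation representation in every
direction given by a choice of signs, with a separate copy of the
reflections for each direction. On an eigenvector of one of our generators,
with nonzero eigenvalue, most copies can be recovered from the first order
term of the perturbation. This cannot happen for both factors at once.

Several ingredients have precedents. Compressing many unitaries into a
bounded number by means of an expander is Ioana's idea \cite{Io21}, also
used in \cite{Io26,Roy1}. Scalar commutation relations close to the trivial
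one obstruct lifting in the work of Ioana, Spaas and Wiersma \cite{ISW}.
Our use of a Hadamard matrix is an operator form of Lindsey's lemma. Prefix
projections underlie the free Hilbert transforms of Mei and Ricard
\cite{MR}. Rapid polynomial approximation and Markov--Bernstein
inequalities are the tools of the polynomial approach to strong convergence
\cite{CGTH,MdlS}.

\section{The construction of the reflections}\label{sec:reflections}

\subsection{Weyl unitaries over an expander}
A \emph{reflection} is a self-adjoint unitary. For \(n\ge3\), put
\(Y=(\Z/2^n\Z)^2\), \(N=|Y|=4^n\) and \(\theta=2\pi/n\). By the theorem of
Gabber and Galil \cite{GG}, in the form of \cite[Theorem~8.2]{HLW}, there
are permutation matrices \(R_1,\ldots,R_8\) on \(\ell_2(Y)\) whose average
\(W\) is symmetric and has norm at most \(\mu=5\sqrt2/8\) on the orthogonal
complement of the constants. Hence
\begin{equation}\label{eq:expander}
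 \|W^L\delta_x\|^2\le N^{-1}+\mu^{2L}\qquad(x\in Y,\ L\ge1).
\end{equation}
Let \((\chi_{xy})_{x,y\in Y}\) be a Hadamard matrix. Its entries are
\(\pm1\) and its norm is \(N^{1/2}\). On \(L_n^0=\ell_2((\Z/n\Z)^Y)\),
define unitaries by
\[
 Z_x\delta_w=e^{\ii\theta w_x}\delta_w,\qquad
 Z'_y\delta_w=\delta_{w+(\chi_{xy})_{x\in Y}}.
\]
They satisfy
\begin{equation}\label{eq:weyl}
 Z_xZ'_y=e^{\ii\theta\chi_{xy}}Z'_yZ_x.
\end{equation}
Let \(p_x\) be the projection onto \(\C\delta_x\subset\ell_2(Y)\), and let
\(e_{12}\in\mathbb M_2\) be the usual matrix unit. On
\[
 L_n=(\ell_2^2\otimes\ell_2(Y))\otimes L_n^0\otimes
     (\ell_2^2\otimes\ell_2(Y)),
\]
consider the operators
\[
\begin{array}{c@{\qquad}c@{\qquad}c}
 j&V_j&V'_j\\[2pt]\hline
 1,\ldots,8&(e_{12}\otimes R_j)\otimes1\otimes1
           &1\otimes1\otimes(e_{12}\otimes R_j)\\[2pt]
 9&\sum_x(e_{12}\otimes p_x)\otimes Z_x\otimes1
  &\sum_y1\otimes Z'_y\otimes(e_{12}\otimes p_y).
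\end{array}
\]
Then \(h_{j,n}=V_j+V_j^*\) and \(h'_{j,n}=V'_j+V_j'^*\) are reflections.
The commutator \([h_{j,n},h'_{l,n}]\) is zero unless \(j=l=9\). In that
case, it has one nonzero block in each row and column, of the form
\([Z_x^{\pm1},Z_y'^{\pm1}]\). By \eqref{eq:weyl},
\begin{equation}\label{eq:smallcomm}
 \max_{j,l}\|[h_{j,n},h'_{l,n}]\|\le2\pi/n.
\end{equation}

\subsection{A uniform estimate}
Put \(\eta=48^{-2}\). It is essential that this constant does not depend on
the integer \(d\) below.

\begin{proposition}\label{prop:base}
For every \(d\ge1\) there is \(n(d)\) such that the following holds for
\(n\ge n(d)\). Let \(M\subset\B(K)\) be a von Neumann algebra, and let
\(a_j\in M\otimes\mathbb M_d\) and \(a'_j\in M'\otimes\mathbb M_d\),
\(1\le j\le9\), be self-adjoint. Then, on \(K\otimes\ell_2^d\otimes L_n\),
\[
 \sum_{j=1}^9\bigl((a_j\otimes1-1\otimes h_{j,n})^2
      +(a'_j\otimes1-1\otimes h'_{j,n})^2\bigr)\ge\eta.
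\]
\end{proposition}
\begin{proof}
We omit the index \(n\) and the identity tensor factors. With
\(\sgn0=1\), we have \(|\sgn t-h|\le2|t-h|\) for \(t\in\mathbb R\) and
\(h=\pm1\). Since \(a_j\) commutes with \(h_j\), and \(a_j'\) with
\(h_j'\), it is enough to prove the lower bound \(24^{-2}\) when all
\(a_j,a'_j\) are reflections. Fix a unit vector \(\xi\), and put
\[
 \delta^2=\sum_{j=1}^9\bigl(\|a_jh_j\xi-\xi\|^2+\|a'_jh'_j\xi-\xi\|^2\bigr).
\]
We must show that \(\delta\ge1/24\).

Let \(X=\frac18\sum_{j\le8}a_jh_j\), and let \(P\) be its spectral
projection for \([\mu^{1/4},1]\). Define \(P'\) in the same way from
\(a'_jh'_j\). Since \(\langle(1-X)\xi,\xi\rangle\le\delta^2/16\) and
\(1-\mu^{1/4}>1/64\), we have \(\|P\xi-\xi\|\le2\delta\). Likewise
\(\|P'\xi-\xi\|\le2\delta\). Therefore
\begin{equation}\label{eq:lower}
 \|Pa_9h_9P\,P'a'_9h'_9P'\|\ge1-12\delta.
\end{equation}

For the upper bound, let \(p_x\) act on the first copy of \(\ell_2(Y)\).
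The block \(p_yXp_x\) is an off-diagonal \(2\times2\) matrix whose two
entries have norm at most \(W(y,x)=W(x,y)\). Thus
\(\|p_yX^Lp_x\|\le W^L(y,x)\). Take the least \(L\) with
\(\mu^{2L}\le N^{-1}\). By \eqref{eq:expander},
\[
 \|Pp_x\|^2\le\mu^{-L/2}\|X^Lp_x\|^2\le2\mu^{-1/2}N^{-3/4}
 \le\gamma:=3N^{-3/4}.
\]
Put \(A_{x,1}=Pa_9e_{12}p_xP\) and \(A_{x,-1}=A_{x,1}^*\). These operators
act trivially on \(L_n^0\), and
\[
 Pa_9h_9P=\sum_{\iota=\pm1}\sum_xA_{x,\iota}Z_x^\iota.
\]
Since \(p_xPp_x\le\gamma p_x\), both \(\sum_xA_{x,\iota}^*A_{x,\iota}\) and
\(\sum_xA_{x,\iota}A_{x,\iota}^*\) are at most \(\gamma\). The same bounds
hold if we replace each \(A_{x,\iota}\) by its \((\alpha,\beta)\) entry
\(A_{x,\iota}^{\alpha\beta}\) with respect to \(\mathbb M_d\). Define
\(A'_{y,\iota}\) similarly. All entries of \(A_{x,\iota}\) commute with all
entries of \(A'_{y,\iota'}\).

The operator in \eqref{eq:lower} is now a sum of \(4d^3\) terms. Each is a
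matrix unit of \(\mathbb M_d\) tensored with \(\sum_{x,y}B_xB'_y\), where
\[
 B_x=A_{x,\iota}^{\alpha\beta}Z_x^{\iota},\qquad
 B'_y=(A'_{y,\iota'})^{\beta\beta'}(Z'_y)^{\iota'}.
\]
Relation \eqref{eq:weyl} and \(\chi_{xy}^2=1\) give
\[
 \chi_{xy}B'_yB_x=(\chi_{xy}\cos\theta-\ii\iota\iota'\sin\theta)B_xB'_y.
\]
Each of \(\sum\chi_{xy}B_xB'_y\) and \(\sum\chi_{xy}B'_yB_x\) is the product
of a row of norm at most \(\gamma^{1/2}\), a Hadamard matrix, and a column
of norm at most \(\gamma^{1/2}\). Summing the last identity over \(x,y\),
we get \(\|\sum B_xB'_y\|\le2N^{1/2}\gamma/\sin\theta\). Hence
\[
 1-12\delta\le\frac{24d^3\,2^{-n/2}}{\sin(2\pi/n)}.
\]
The right side is at most \(1/2\) when \(n\) is large in terms of \(d\).
\end{proof}

\subsection{Several copies at once}\label{sec:copies}
Let \(E\) be a unital \(C^*\)-algebra with commuting unital subalgebras
\(E_1,E_2\), and let \(t\ge1\). Fix a free ultrafilter \(\omega\) on
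\(\mathbb N\). Let \(\omega^t\) be the ultrafilter on \(\mathbb N^t\) which
computes \(\lim_{n_1\to\omega}\cdots\lim_{n_t\to\omega}\), so that the
limit in \(n_t\) is taken first. Form the norm ultraproduct
\[
 \mathcal D=\prod_{\omega^t}
 E\otimes\B(L_{n_1})\otimes\cdots\otimes\B(L_{n_t}).
\]
It contains \(E\). For \(1\le\nu\le t\), the factor \(\B(L_{n_\nu})\)
contributes reflections \(h_j^\nu,h_j'^\nu\in\mathcal D\). By
\eqref{eq:smallcomm}, any two different families among \(E_1\), \(E_2\),
\((h_j^\nu)_j\) and \((h_j'^\nu)_j\), \(1\le\nu\le t\), commute. Put
\[
 \A_\nu=C^*(E_1,\,h_j^{\nu'}:j\le9,\ \nu'\ne\nu),\qquad
 \A'_\nu=C^*(E_2,\,h_j'^{\nu'}:j\le9,\ \nu'\ne\nu).
\]

\begin{proposition}\label{prop:copies}
For every \(\nu\) and all self-adjoint \(a_j\in\A_\nu\),
\(a'_j\in\A'_\nu\), we have
\[
 \sum_{j=1}^9\bigl((a_j-h_j^\nu)^2+(a'_j-h_j'^\nu)^2\bigr)\ge\eta
 \qquad\text{in }\mathcal D.
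\]
\end{proposition}
\begin{proof}
By density, we may take \(a_j,a'_j\) to be formally self-adjoint
polynomials in the indicated generators. Evaluating them at
\(\mathbf n=(n_1,\ldots,n_t)\) gives positive representatives
\(z_{\mathbf n}\) of the left side, bounded by some constant \(R\).

Fix \(n_1,\ldots,n_{\nu-1}\), put \(d=\prod_{\nu'<\nu}\dim L_{n_{\nu'}}\),
and fix \(n_\nu\ge n(d)\). Let \(\mathcal D_0\) be the ultraproduct formed
as above from \(E\) and the factors with \(\nu'>\nu\), so that
\(\mathcal D_0=E\) if \(\nu=t\). Represent it faithfully on a Hilbert
space. Let \(M\) be the von Neumann algebra generated by \(E_1\) and the
\(h_j^{\nu'}\) with \(\nu'>\nu\). Then \(M'\) contains \(E_2\) and the
\(h_j'^{\nu'}\) with \(\nu'>\nu\). Ultraproducts commute with tensoring by
a fixed matrix algebra. Hence Proposition~\ref{prop:base}, applied in
\(\mathcal D_0\otimes\mathbb M_d\otimes\B(L_{n_\nu})\), gives
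\[
 \lim_{n_{\nu+1}\to\omega}\cdots\lim_{n_t\to\omega}
 \|R-z_{\mathbf n}\|\le R-\eta.
\]
Now take the limits in \(n_\nu,\ldots,n_1\), in this order.
\end{proof}

\section{Passing to smooth elements}\label{sec:smooth}
This section concerns the single free group \(\Gamma\). Let \(\lambda\) be
its regular representation and \(J=\ker\lambda\subset C^*(\Gamma)\). An
element belongs to \(J\) exactly when all its Fourier coefficients vanish.
In particular \(J\cap\C[\Gamma]=0\), so we need to differentiate elements
which are not polynomials.

\subsection{Derivatives and prefix projections}
Let \(\mathcal P_n\subset C^*(\Gamma)\) be the span of the words of length
at most \(n\). For \(w\ne e\), let \(P_w\) be the linear map on
\(\C[\Gamma]\) which fixes the reduced words beginning with \(w\) and kills
the others.

Let \(u\) be a unitary representation of \(\Gamma\) in a unital
\(C^*\)-algebra. Let \(y=(y_s)_{s\in\Sigma}\) be a family of self-adjoint
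elements of that algebra, and put \(\|y\|=\max_s\|y_s\|\). We define a
representation \(u^y\) and a derivative by
\[
 u^y(s)=e^{\ii y_s}u(s)\quad(s\in\Sigma),\qquad
 \partial_y^uf=\frac{d}{dt}\Big|_{t=0}u^{ty}(f)\quad(f\in\C[\Gamma]).
\]
Differentiating a reduced word letter by letter gives
\begin{equation}\label{eq:fox}
 \partial_y^uf=\ii\sum_{w\ne e}y(w)\,u(P_wf),
\end{equation}
where, according to the last letter of the reduced word \(w\),
\[
 y(w)=\begin{cases}
 u(g)y_su(g)^*,&w=gs,\\
 -u(w)y_su(w)^*,&w=gs^{-1},
 \end{cases}\qquad(s\in\Sigma).
\]
Thus \(y(w)=\pm u(g)y_su(g)^*\), where \((g,gs)\) now denotes the last edge
on the geodesic from \(e\) to \(w\). Different words \(w\) give different
pairs \((g,s)\), and the pair \((e,s)\) comes from \(w=s\), with the sign
\(+\).

\begin{lemma}\label{lem:bernstein}
For \(f\in\mathcal P_n\) and families \(y,z\) as above,
\begin{align}
 \|\partial_y^uf\|&\le n\|y\|\|f\|,\label{eq:b1}\\
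 \|\partial_z^{u^y}f-\partial_z^uf\|&\le n^2\|y\|\|z\|\|f\|,\label{eq:b2}\\
 \|u^y(f)-u(f)-\partial_y^uf\|&\le n^2\|y\|^2\|f\|.\label{eq:b3}
\end{align}
For every representation \(\pi\) of \(\Gamma\) and every unit vector
\(\xi\),
\begin{equation}\label{eq:b4}
 \Bigl(\sum_{w\ne e}\|\pi(P_wf)\xi\|^2\Bigr)^{1/2}\le n\|f\|.
\end{equation}
\end{lemma}
\begin{proof}
Bernstein's inequality \cite[Chapter~11]{Boas} states that an entire
function of exponential type at most \(\tau\), bounded by \(B\) on the real
line, has derivative bounded by \(\tau B\) there. It extends to Banach space
values by duality. The function \(t\mapsto u^{ty}(f)\) is entire, of type at
most \(n\|y\|\), and bounded by \(\|f\|\) for real \(t\). This gives
\eqref{eq:b1}. The function \(t\mapsto\partial_z^{u^{ty}}f\) also has type
at most \(n\|y\|\), and \eqref{eq:b1} bounds it on the real line. This
gives \eqref{eq:b2}. Since
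\(u^y(f)-u(f)=\int_0^1\partial_y^{u^{ty}}f\,dt\), we obtain \eqref{eq:b3}.

For \eqref{eq:b4}, let \(u\) be the tensor product of \(\pi\) with the
Bernoulli shift on \(L_2(\{-1,1\}^{\Gamma\times\Sigma})\). Let \(y_s\) be
multiplication by the coordinate \((e,s)\). Up to sign, the \(y(w)\) are
distinct coordinates. By \eqref{eq:fox}, the left side of \eqref{eq:b4} is
the norm of \((\partial_y^uf)(\xi\otimes1)\). Apply \eqref{eq:b1}.
\end{proof}

Call \(f\in C^*(\Gamma)\) \emph{smooth} if there are
\(f_n\in\mathcal P_n\) with \(\|f-f_n\|=O(n^{-r})\) for every \(r\). The
smooth elements form a \(*\)-algebra. Suppose that \(\Lambda\) is a linear
map from \(\C[\Gamma]\) to a Banach space, with
\(\|\Lambda|_{\mathcal P_n}\|\le Bn^2\) for \(n\ge1\). Summing the
differences \(\Lambda(f_{n+1}-f_n)\) shows that \(\Lambda f_n\) converges
faster than any power of \(n\), uniformly in \(\Lambda\) for fixed \(B\).
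The limit \(\Lambda f\) does not depend on \((f_n)\), and
\(\|\Lambda f\|\le C_fB\), where \(C_f\) depends only on \(f\).

In this way \(\partial_y^u\) and \(P_w\) extend to smooth elements, and
\eqref{eq:b1}--\eqref{eq:b4} hold with \(C_f\) in place of \(n\|f\|\) and
\(n^2\|f\|\). The Leibniz rule passes to the limit. Each \(P_wf\) is
smooth, and each of its Fourier coefficients is either zero or the
corresponding coefficient of \(f\). Hence \(P_w\) preserves the space
\(J^\infty\) of smooth elements of \(J\).

\begin{lemma}\label{lem:dense}
The space \(J^\infty\) is dense in \(J\).
\end{lemma}
\begin{proof}
Let \(f\in J\) be self-adjoint and \(\delta>0\). Choose a self-adjoint
\(x\in\C[\Gamma]\) with \(\|x-f\|<\delta\). Then \(\|\lambda(x)\|<\delta\).
Choose a \(C^\infty\) function \(\phi\) which vanishes on
\([-\delta,\delta]\) and satisfies \(|\phi(t)-t|\le2\delta\) on
\(\mathbb R\). Then \(\phi(x)\in J\) and \(\|\phi(x)-f\|\le3\delta\). By
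Jackson's theorem on polynomial approximation, \(\phi(x)\) is smooth.
\end{proof}

\subsection{Generators of the kernel of the regular representation}
Let \(\mathcal Q\subset J\) be the set of self-adjoint elements
\begin{equation}\label{eq:Q}
 Q=\ii f_0^*\bigl(f^*(P_sf)-(P_sf)^*f\bigr)f_0
 \qquad(f,f_0\in J^\infty,\ s\in\Sigma).
\end{equation}

\begin{proposition}\label{prop:generate}
The closed ideal of \(C^*(\Gamma)\) generated by \(\mathcal Q\) is \(J\).
\end{proposition}
\begin{proof}
Let \(\pi\) be a representation which vanishes on \(\mathcal Q\). We must
show that \(\pi(J)=0\). Call a linear map \(T:J^\infty\to J^\infty\)
\emph{symmetric} if
\[
 \pi(f_1^*\,Tf_2)=\pi((Tf_1)^*f_2)\qquad(f_1,f_2\in J^\infty).
\]
By Lemma~\ref{lem:dense}, we may let \(f_0\) run through an approximate
unit of \(J\) in the equality \(\pi(Q)=0\). Polarization then shows that
\(P_s\) is symmetric for \(s\in\Sigma\).

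Let \(L_g\) be left multiplication by \(g\in\Gamma\). If \(T\) is
symmetric, so are \(1-T\) and \(L_gTL_g^{-1}\). For reduced words \(w=gs\)
and \(w=gs^{-1}\), we have, respectively,
\[
 P_w=L_gP_sL_g^{-1},\qquad P_w=L_w(1-P_s)L_w^{-1}.
\]
These identities hold on words and pass to smooth elements. Therefore
every \(P_w\) is symmetric.

Fix \(f\in J^\infty\), a unit vector \(\xi\) and \(n\ge1\). If \(w\ne w'\)
both have length \(n\), then
\(\pi((P_wf)^*P_{w'}f)=\pi(f^*P_wP_{w'}f)=0\). Moreover,
\(f-\sum_{|w|=n}P_wf\) is the Fourier sum of \(f\) over the words of length
less than \(n\), and this sum is zero. Consequently
\[
 \sum_{|w|=n}\|\pi(P_wf)\xi\|^2=\|\pi(f)\xi\|^2\qquad(n\ge1).
\]
The left side is summable in \(n\), by \eqref{eq:b4} for smooth elements.
Thus \(\pi(f)\xi=0\), and Lemma~\ref{lem:dense} completes the proof.
\end{proof}

\section{Recovering the reflections from a perturbation}\label{sec:recover}

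\subsection{Derivatives in random directions}
Fix finite quotients \(\Omega_r\) of \(\Gamma\) such that each \(g\ne e\)
has nontrivial image in \(\Omega_r\) for large \(r\). A \emph{system} over
\(\Omega_r\) consists of a unitary representation \(u\) of \(\Gamma\) and
projections \((p_x)_{x\in\Omega_r}\), with sum \(1\), such that
\(u(g)p_xu(g)^*=p_{gx}\). We identify a function \(\beta\) on \(\Omega_r\)
with \(\sum_x\beta(x)p_x\).

Let \(\mathcal B_r\) be the finite set of all families
\(b=(b_{j,s})_{1\le j\le9,\,s\in\Sigma}\) of functions
\(\Omega_r\to\{-1,1\}\). Write \(b_j=(b_{j,s})_{s\in\Sigma}\), and let
\(\mathbb E\) be the average over \(\mathcal B_r\). Fix \(f,f_0,s\) and
\(Q\) as in \eqref{eq:Q}, and put \(F=ff_0\). For \(1\le j,l\le9\), set
\begin{align*}
 a_j(u,b)&=u(F)^*\,b_{j,s}\,u(F),\\
 D_{jl}(u,b)&=(\partial^u_{b_l}F)^*\,b_{j,s}\,u(F)
              +u(F)^*\,b_{j,s}\,\partial^u_{b_l}F.
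\end{align*}
Thus \(D_{jl}\) is the derivative of \(a_j\) in the direction \(b_l\).

\begin{lemma}\label{lem:random}
As \(r\to\infty\), we have
\[
 \mathbb E\|a_j(u,b)\xi\|^2\longrightarrow0,\qquad
 \mathbb E\|D_{jl}(u,b)\xi-\delta_{jl}u(Q)\xi\|^2\longrightarrow0,
\]
uniformly over all systems over \(\Omega_r\) and all unit vectors \(\xi\).
\end{lemma}
\begin{proof}
For operators \(A,A'\) depending on the system and on \(b\), write
\(A\sim A'\) if \(\mathbb E\|(A-A')\xi\|^2\to0\) with the stated
uniformity. This relation is preserved by sums and by uniform norm limits.
It is preserved by left multiplication by uniformly bounded operators, and
by right multiplication by uniformly bounded operators which do not depend
on \(b\).

Let \(z\in J\) and \(z_0\in\C[\Gamma]\). For large \(r\), the operators
\(u(g)p_x\), with \(g\) in the support of \(z_0\), have orthogonal ranges.
Hence
\(\|u(z_0)p_x\|\le\|z_0\|_{\ell_2}\le\|\lambda(z_0)\|\le\|z-z_0\|\).
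Letting \(z_0\) approach \(z\), we see that
\begin{equation}\label{eq:diffuse}
 \max_{x\in\Omega_r}\|u(z)p_x\|\longrightarrow0
 \quad\text{uniformly over all systems.}
\end{equation}

Fix \(g\in\Gamma\) and \(s_1\in\Sigma\). Let \(\beta(x)\) be either
\(b_{l,s_1}(g^{-1}x)\), or \(b_{j,s}(x)b_{l,s_1}(g^{-1}x)\) with
\((l,s_1,g)\ne(j,s,e)\). We claim that \(\mathbb E\beta(x)\beta(x')=0\) for
\(x\ne x'\) and large \(r\). This follows at once from independence, except
in the second case when \((l,s_1)=(j,s)\). There a nonzero expectation
requires the four points \(x,g^{-1}x,x',g^{-1}x'\) to coincide in pairs.
That forces \(g^2=e\) in \(\Omega_r\), which fails for large \(r\) because
\(\Gamma\) is torsion free. The claim gives
\[
 \mathbb E\|u(z)\beta\xi\|^2=\sum_x\|u(z)p_x\xi\|^2
 \le\max_x\|u(z)p_x\|^2.
\]
By \eqref{eq:diffuse}, \(u(z)\beta\sim0\) for every \(z\in J\).

Write \(\partial=\partial^u_{b_l}\). For \(z\in J\) and smooth \(v\), it
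follows that
\begin{gather}
 u(z)b_{j,s}\sim0,\qquad u(z)\,\partial v\sim0,\label{eq:r1}\\
 u(z)b_{j,s}\,\partial v\sim\ii\delta_{jl}u(z\,P_sv),\qquad
 u(z)(\partial v)^*b_{j,s}\sim-\ii\delta_{jl}u(z(P_sv)^*).\label{eq:r2}
\end{gather}
Indeed, by uniform approximation we may assume that \(v\in\C[\Gamma]\).
Expand \(\partial v\) by \eqref{eq:fox}. The product \(b_{j,s}b_l(w)\) is
\(1\) if \(l=j\) and \(w=s\). Otherwise it is, up to sign, one of the
functions \(\beta\) above. For the last relation we also use
\(z(P_wv)^*\in J\).

Now \(a_j(u,b)\sim0\) by \eqref{eq:r1}. The Leibniz rule gives
\[
 \begin{aligned}
 D_{jl}(u,b)={}&(\partial f_0)^*u(f^*)b_{j,s}u(F)
       +u(F^*)b_{j,s}u(f)\,\partial f_0\\
 &+u(f_0^*)(\partial f)^*b_{j,s}u(F)+u(F^*)b_{j,s}(\partial f)u(f_0).
 \end{aligned}
\]
The first line is equivalent to \(0\) by \eqref{eq:r1}. The second is
equivalent to \(\delta_{jl}u(Q)\) by \eqref{eq:r2}.
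\end{proof}

\subsection{The perturbed representations}\label{sec:perturbed}
Primes will denote the objects associated with \(\Gamma'\), such as \(J'\),
\(\mathcal Q'\), \(\Omega'_r\) and \(\mathcal B'_r\). Fix \(r\) and
\(0<\eps\le1\), and enumerate \(\mathcal B_r\times\mathcal B'_r\) as
\((b^\nu,b'^\nu)_{\nu=1}^t\). For \(\mathbf n=(n_1,\ldots,n_t)\), define a
representation \(\tau_{\mathbf n}\) of \(\Gamma*\Gamma'\) on
\[
 \ell_2(\Omega_r)\otimes\ell_2(\Omega'_r)\otimes
 L_{n_1}\otimes\cdots\otimes L_{n_t}
\]
by
\begin{equation}\label{eq:tau}
 \begin{aligned}
 \tau_{\mathbf n}(s)&=\exp\Bigl(\ii\eps\sum_{\nu,j}
       b^\nu_{j,s}\,h_{j,n_\nu}\Bigr)\lambda_{\Omega_r}(s)&&(s\in\Sigma),\\
 \tau_{\mathbf n}(s')&=\exp\Bigl(\ii\eps\sum_{\nu,j}
       b'^\nu_{j,s'}\,h'_{j,n_\nu}\Bigr)\lambda_{\Omega'_r}(s')
       &&(s'\in\Sigma').
 \end{aligned}
\end{equation}
Here \(\lambda_{\Omega_r}\) and \(\lambda_{\Omega'_r}\) are left
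translations, the functions act by multiplication, and
\(h_{j,n_\nu},h'_{j,n_\nu}\) act on the \(\nu\)th factor \(L_{n_\nu}\).

We apply Section~\ref{sec:copies} to
\(E=C^*(G)\otimes\B(\ell_2(\Omega_r))\otimes\B(\ell_2(\Omega'_r))\) and its
subalgebras
\[
 E_1=C^*(\Gamma)\otimes\B(\ell_2(\Omega_r))\otimes1,\qquad
 E_2=C^*(\Gamma')\otimes1\otimes\B(\ell_2(\Omega'_r)).
\]
The classes of \((g\otimes\tau_{\mathbf n}(g))_{\mathbf n}\) define
representations \(u\) of \(\Gamma\) and \(u'\) of \(\Gamma'\) in
\(\mathcal D\). The first takes values in the algebra generated by \(E_1\)
and the \(h_j^\nu\), and the second in the algebra generated by \(E_2\) and
the \(h_j'^\nu\). So they commute, and define a \(*\)-homomorphism
\(\pi_{\eps,r}:C^*(G)\to\mathcal D\). With the coordinate projections,
\(u\) and \(u'\) are systems over \(\Omega_r\) and \(\Omega'_r\).

\begin{proposition}\label{prop:key}
Let \(Q\in\mathcal Q\) and \(Q'\in\mathcal Q'\). There is a constant \(C\)
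such that, for every \(0<\eps\le1\) and all sufficiently large \(r\),
\[
 \|\pi_{\eps,r}(QQ')\|\le C\eps.
\]
\end{proposition}
\begin{proof}
Fix expressions \eqref{eq:Q} for \(Q\) and \(Q'\). All implicit constants
depend only on these expressions. In particular, they do not depend on
\(\eps\), \(r\) or \(t\).

The elements \(u(Q)\) and \(u'(Q')\) are self-adjoint and commute. Choose a
character of the unital algebra they generate whose values \(c,c'\) on them
satisfy \(|cc'|=\|\pi_{\eps,r}(QQ')\|\). We may assume \(cc'\ne0\). Extend
the character to a state of \(\mathcal D\). Its GNS vector \(\xi\)
satisfies \(u(Q)\xi=c\xi\) and \(u'(Q')\xi=c'\xi\).

By Lemma~\ref{lem:random}, if \(r\) is large in terms of \(\eps\) and the
fixed expressions, there is \(b\in\mathcal B_r\) with
\begin{equation}\label{eq:goodb}
 \|a_j(u,b)\xi\|\le\eps^2,\qquad
 \|D_{jl}(u,b)\xi-\delta_{jl}c\xi\|\le\eps\qquad(1\le j,l\le9).
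\end{equation}
Choose \(b'\in\mathcal B'_r\) in the same way for \(u'\). Since all pairs
occur in \eqref{eq:tau}, we have \((b,b')=(b^\nu,b'^\nu)\) for some \(\nu\).

We now remove the \(\nu\)th perturbation from \(u\). Put
\(y=\sum_lh_l^\nu b_l\) and \(u_0=u^{-\eps y}\), so that \(\|y\|\le9\) and
\(u=u_0^{\eps y}\). Summands in \eqref{eq:tau} with different values of
\(\nu\) commute. Therefore \(u_0\) takes values in \(\A_\nu\), and
\(a_j(u_0,b)\) is a self-adjoint element of \(\A_\nu\). The reflections
\(h_l^\nu\) commute with \(\A_\nu\), so
\(\partial_y^{u_0}F=\sum_lh_l^\nu\,\partial_{b_l}^{u_0}F\). Using
Lemma~\ref{lem:bernstein} for the smooth element \(F\), we obtain, in norm,
\[
 \begin{aligned}
 a_j(u,b)&=a_j(u_0,b)+\eps\sum_lh_l^\nu D_{jl}(u_0,b)+O(\eps^2)\\
         &=a_j(u_0,b)+\eps\sum_lh_l^\nu D_{jl}(u,b)+O(\eps^2).
 \end{aligned}
\]
Apply this to \(\xi\) and use \eqref{eq:goodb}. The self-adjoint elements
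\(\tilde a_j=-(\eps c)^{-1}a_j(u_0,b)\) of \(\A_\nu\) satisfy
\[
 \|(\tilde a_j-h_j^\nu)\xi\|=O(\eps/|c|).
\]
The same argument gives self-adjoint \(\tilde a'_j\in\A'_\nu\) with
\(\|(\tilde a'_j-h_j'^\nu)\xi\|=O(\eps/|c'|)\). By
Proposition~\ref{prop:copies}, the squares of these eighteen norms add up
to at least \(\eta\). Hence \(\min(|c|,|c'|)=O(\eps)\). Since
\(|c|\le\|Q\|\) and \(|c'|\le\|Q'\|\), we conclude that \(|cc'|=O(\eps)\).
\end{proof}

\section{Proofs of the main results}

\subsection{The norm \texorpdfstring{\(\|\cdot\|_0\)}{} and the lifts}
Let \(I\) be the closed ideal of \(C^*(G)\) generated by \(JJ'\). We
identify positive definite functions with positive functionals.

\begin{lemma}\label{lem:ideal}
The norm \(\|\cdot\|_0\) is the norm of \(C^*(G)/I\). A state \(\varphi\)
of \(C^*(G)\) vanishes on \(I\) if and only if it satisfies
Theorem~\ref{thm:main}\textup{(iii)}.
\end{lemma}
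\begin{proof}
A representation which is tempered on one factor kills \(J\) or \(J'\), and
hence \(I\). Conversely, let \(\pi\) be a representation on \(K\) with
\(\pi(I)=0\). The closed span of \(\pi(J)K\) is \(G\)-invariant. The ideal
\(J'\) acts by zero on it, and \(J\) acts by zero on its orthogonal
complement. This proves the first assertion. Applied to a GNS
representation, it also gives the decomposition in (iii).

Finally, suppose that \(\varphi_1|_\Gamma\) is tempered. Then \(J\) kills
the GNS vector of \(\varphi_1\). Since \(J\) is an ideal of \(C^*(\Gamma)\)
and commutes with \(\Gamma'\), it kills the whole GNS space. Thus
\(\varphi_1(I)=0\), and the same argument applies to \(\varphi_2\).
\end{proof}

The existence of lifts is a variant of Fell's absorption principle.

\begin{proposition}\label{prop:lift}
If a state \(\varphi\) vanishes on \(I\), then \(\Theta_\varphi\) is
liftable.
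\end{proposition}
\begin{proof}
The liftable maps form a convex set, which is closed in the point-norm
topology by Arveson's theorem \cite[Theorem~6]{Arv}. By
Lemma~\ref{lem:ideal} and symmetry, we may assume that
\(\varphi|_{\Gamma'}\) is tempered. Haagerup's inequality \cite{Haa} then
gives \(\sum_{|g'|=n}|\varphi(e,g')|^2\le(n+1)^2\). Multiplying \(\varphi\)
by the positive definite functions \(r^{|g'|}\), with \(r\uparrow1\), we
may further assume that \(\varphi|_{\Gamma'}\) is square summable. By
Godement's theorem \cite[13.8.6]{Dix}, it is then a coefficient of the
regular representation of \(\Gamma'\).

Let \((\pi,K,\xi)\) be the GNS representation of \(\varphi\). The vectors
\(\pi(g)\xi\), \(g\in\Gamma\), generate \(K\) under \(\Gamma'\), and all
have the same coefficient on \(\Gamma'\). So \(\pi|_{\Gamma'}\) is
contained in a multiple of the regular representation. After adding a
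summand on which \(\Gamma\) acts trivially, we have
\(K=\ell_2(\Gamma')\otimes K_0\), with \(\Gamma'\) acting by left
translation. Let \(e_{g'}\) be the projection onto
\(\delta_{g'}\otimes K_0\).

In the multiplier algebra of \(C^*(\Gamma*\Gamma')\otimes\mathcal K(K)\),
define unitaries
\[
 \Pi(g')=g'\otimes\pi(g'),\qquad
 \Pi(s)=\Bigl(\sum_{w\in\Gamma'}wsw^{-1}\otimes e_w\Bigr)(1\otimes\pi(s))
\]
for \(g'\in\Gamma'\) and \(s\in\Sigma\). The sum converges strictly. Both
factors of \(\Pi(s)\) commute with \(\Pi(g')\), so \(\Pi\) extends to a
representation of \(G\). Under \(q\otimes\id\), it becomes
\(g\mapsto g\otimes\pi(g)\). Compressing \(\Pi\) to \(\C\xi\) gives a
u.c.p.\ map \(\Psi:C^*(G)\to C^*(\Gamma*\Gamma')\) with
\(q\Psi=\Theta_\varphi\).
\end{proof}

We record two facts about an arbitrary asymptotic representation
\((\sigma_n)\). First, \(\|\sigma_n(x)\|\to0\) for \(x\in\ker q\). If
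\(\Psi\) lifts \(\Theta_\varphi\), it follows that
\begin{equation}\label{eq:approx}
 \|\sigma_n\Psi(g)-\varphi(g)\sigma_n(g)\|\longrightarrow0\qquad(g\in G).
\end{equation}
Second, let \(\beta:C^*(G)\to\B(H_n)\) be u.c.p., and let \(\tr\) be the
normalized trace. Then \(x\otimes\bar y\mapsto\tr(\beta(x)y^*)\) is a state
on \(C^*(G)\otimes\B(\overline{H_n})\). Hence
\begin{equation}\label{eq:pairing}
 \Bigl|\sum_ga_g\tr(\beta(g)\sigma_n(g)^*)\Bigr|\le\|a\|_{\sigma_n}
 \qquad(a\in\C[G]).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:absorption}}
Let \((\sigma_n)\) be any asymptotic representation, and let \(\varphi\) be
a state vanishing on \(I\). Proposition~\ref{prop:lift},
\eqref{eq:approx} and \eqref{eq:pairing} give
\(\varphi(a^*a)\le\liminf_n\|a^*a\|_{\sigma_n}\). Asymptotic
multiplicativity gives \(\|a^*a\|_{\sigma_n}-\|a\|_{\sigma_n}^2\to0\).
Taking the supremum over \(\varphi\) proves the first assertion.

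For the second, choose countable dense subsets of \(\mathcal Q\) and
\(\mathcal Q'\). By Proposition~\ref{prop:key} and a diagonal argument,
there are \(r_n\to\infty\) such that the homomorphisms
\(\pi_n=\pi_{1/n,r_n}\) satisfy \(\|\pi_n(QQ')\|\to0\) for \(Q,Q'\) in
these subsets. By density, this holds for all \(Q\in\mathcal Q\) and
\(Q'\in\mathcal Q'\).

Let \(I_0\) be the kernel of the \(C^*\)-seminorm
\(\limsup_n\|\pi_n(\cdot)\|\) on \(C^*(G)\). For fixed \(Q'\), the set
\(\{x\in C^*(\Gamma):xQ'\in I_0\}\) is a closed ideal containing
\(\mathcal Q\). It contains \(J\) by Proposition~\ref{prop:generate}.
Repeating the argument in the second variable gives \(JJ'\subset I_0\). By
Lemma~\ref{lem:ideal},
\begin{equation}\label{eq:limsup}
 \limsup_n\|\pi_n(a)\|\le\|a\|_0\qquad(a\in\C[G]).
\end{equation}

Fix \(n\), and consider the representations \(\tau_{\mathbf n}\) of
\eqref{eq:tau} with \(\eps=1/n\) and \(r=r_n\). Along \(\omega^t\), the
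norms \(\|[\tau_{\mathbf n}(s),\tau_{\mathbf n}(s')]\|\) tend to zero,
because \(u\) and \(u'\) commute. Also,
\(\|\sum a_g\,g\otimes\tau_{\mathbf n}(g)\|\) tends to \(\|\pi_n(a)\|\).
This convergence is uniform on the compact set of those \(a\) which are
supported in the ball of radius \(n\) and have \(\|a\|_{\ell_1}\le1\).
Choose \(\mathbf n\) for which all these errors are at most \(1/n\), and
put \(\sigma_n=\overline{\tau_{\mathbf n}}\). Then \((\sigma_n)\) is an
asymptotic representation, and \eqref{eq:absorption} follows from
\eqref{eq:limsup} and the first assertion.

Finally, \(\tau_{\mathbf n}(g)\) permutes the blocks indexed by
\(\Omega_{r_n}\times\Omega'_{r_n}\) by translation. Its trace is zero as
soon as \(g\) has nontrivial image in this group.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
From now on, \((\sigma_n)\) is the sequence just constructed, unless stated
otherwise. For operator spaces \(E\subset\B(K)\) and \(E'\subset\B(K')\),
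let \(\|\cdot\|_M\) be the norm which \(\B(K)\tmax\B(K')\) induces on their
algebraic tensor product. Junge and Pisier showed that it does not depend
on the embeddings, that complete contractions act contractively on it, and
that
\begin{equation}\label{eq:JP}
 \|z\|_M\le d_f(E)\|z\|_{\min}\qquad(z\in E\otimes\B(\ell_2))
\end{equation}
for finite-dimensional \(E\); see \cite[Section~4, Theorem~4.5]{JP}.

For \(a\in\C[G]\) and \(n_0\ge1\), put
\[
 z_{n_0}(a)=\sum_ga_g\,g\otimes\bigoplus_{n\ge n_0}\overline{\sigma_n(g)}.
\]
By \eqref{eq:absorption}, \(\|z_{n_0}(a)\|_{\min}\to\|a\|_0\) as
\(n_0\to\infty\). The next lemma is Roydor's amenable trace argument
\cite{Roy1,Roy2} in tensor form.

\begin{lemma}\label{lem:trace}
We have \(\|z_{n_0}(a)\|_M\ge|\sum_ga_g|\).
\end{lemma}
\begin{proof}
Let \(M_\omega\) be the tracial ultraproduct of the algebras \(\B(H_n)\).
The sequence \((\sigma_n)\) defines a \(*\)-homomorphism
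\(C^*(G)\to M_\omega\) which induces the canonical trace. Since \(G\) is
residually finite, this trace is amenable. So the homomorphism extends to a
u.c.p.\ map \(\B(K)\to M_\omega\), where \(C^*(G)\subset\B(K)\)
\cite[Theorem~3.1.6]{Brown}. Taking diagonal blocks defines a u.c.p.\ map
from \(\B(\bigoplus_{n\ge n_0}\overline{H_n})\) to \(\overline{M_\omega}\).
Compose the maximal tensor product of these two maps with the state
\(x\otimes\bar y\mapsto\tr_\omega(xy^*)\) of
\(M_\omega\tmax\overline{M_\omega}\). The resulting state takes the value
\(\sum_ga_g\) at \(z_{n_0}(a)\).
\end{proof}

\begin{proposition}\label{prop:factor}
Suppose that the restriction of \(\Theta_\varphi\) to each
finite-dimensional operator system factors, by complete contractions,
through a \(C^*\)-algebra which locally embeds into \(C^*(\F_\infty)\).
Then \(\varphi(I)=0\).
\end{proposition}
\begin{proof}
Given \(a\in\C[G]\), write \(\Theta_\varphi=vw\) as in the hypothesis, on
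an operator system containing the support of \(a\). Apply
Lemma~\ref{lem:trace} to \(\Theta_\varphi(a)\), and then use \eqref{eq:JP}:
\[
 |\varphi(a)|\le\|(vw\otimes\id)z_{n_0}(a)\|_M
 \le\|(w\otimes\id)z_{n_0}(a)\|_M\le\|z_{n_0}(a)\|_{\min}.
\]
Letting \(n_0\to\infty\), we get \(|\varphi(a)|\le\|a\|_0\).
\end{proof}

In Theorem~\ref{thm:main}, (i) clearly implies (ii). Since
\(C^*(\Gamma*\Gamma')\subset C^*(\F_\infty)\),
Proposition~\ref{prop:factor} and Lemma~\ref{lem:ideal} show that (ii)
implies (iii). Lemma~\ref{lem:ideal} and Proposition~\ref{prop:lift} show
that (iii) implies (i).\qed

\subsection{Proof of Theorem~\ref{thm:kappa}}
Put \(\vartheta=1-\kappa_{k,m}\) and
\[
 \alpha=\frac{1-\rho_m}{2-\rho_k-\rho_m},\qquad\alpha'=1-\alpha.
\]
Then \(\alpha\rho_k+\alpha'=\alpha+\alpha'\rho_m=\vartheta\). Consider
\[
 a_0=\frac{\alpha}{2k}\sum_{s\in\Sigma}(s+s^{-1})
     +\frac{\alpha'}{2m}\sum_{s\in\Sigma'}(s+s^{-1}).
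\]
By Kesten's theorem, \(\frac1{2k}\sum_{s\in\Sigma}\lambda(s+s^{-1})\) has
spectrum \([-\rho_k,\rho_k]\). Hence \(\|a_0\|_0=\vartheta\). The
coefficients of \(a_0\) are positive and sum to \(1\). So, for every
u.c.p.\ map \(\beta:C^*(G)\to\B(H_n)\), inequality \eqref{eq:pairing} gives
\[
 \max_s\|\beta(s)-\sigma_n(s)\|\ge1-\|a_0\|_{\sigma_n}.
\]
The right side tends to \(\kappa_{k,m}\). Thus
\(\kappa(\eps)\ge\kappa_{k,m}\) for every \(\eps>0\).

For the converse, take a state of \(C^*_r(\Gamma)\) with value \(\rho_k\)
on Kesten's operator. Average it over the automorphisms which permute and
invert the generators. This gives a tempered positive definite function
\(\psi\) with \(\psi(e)=1\) and \(\psi(s^{\pm1})=\rho_k\) for
\(s\in\Sigma\). Define \(\psi'\) on \(\Gamma'\) in the same way. The
function
\[
 \varphi_+(g,g')=\alpha\psi(g)+\alpha'\psi'(g')
\]
satisfies (iii), and equals \(\vartheta\) on all generators and their
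inverses. Let \(\Psi_+\) be a u.c.p.\ lift of its multiplier. For an
arbitrary asymptotic representation \((\sigma_n)\), apply Stinespring's
theorem to \(\sigma_n\Psi_+\). By \eqref{eq:approx},
\[
 \limsup_n\dil\bigl((\sigma_n(s))_s\bigr)\le1-\vartheta=\kappa_{k,m}.
\]
Hence \(\lim_{\eps\to0}\kappa(\eps)\le\kappa_{k,m}\).\qed

\subsection{Proof of Theorem~\ref{thm:local}}
Since \(a_0\in S\), Lemma~\ref{lem:trace} and \eqref{eq:JP} give
\(1\le d_f(S)\|z_{n_0}(a_0)\|_{\min}\). Letting \(n_0\to\infty\), we obtain
\(d_f(S)\ge1/\vartheta\).

The function \(\varphi_-(g,g')=(-1)^{|g|+|g'|}\varphi_+(g,g')\) also
satisfies (iii). Let \(\Psi_-\) be a u.c.p.\ lift of its multiplier, and
put
\[
 j=\frac{1+\vartheta}{2\vartheta}\Psi_+
   -\frac{1-\vartheta}{2\vartheta}\Psi_-.
\]
Then \(\|j\|_{\mathrm{cb}}\le1/\vartheta\), and \(qj\) is the identity on
\(S\). Therefore \(d_f(S)\le1/\vartheta\).

Finally, let \(p>2\). Recall that \(C^*_{\ell_p}(G)\) is the completion of
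\(\C[G]\) with respect to the representations which have a dense subspace
of vectors with coefficients in \(\ell_p(G)\). Choose
\[
 (2k-1)^{-1/2}<r<(2k-1)^{-1/p},\qquad(2m-1)^{-1/2}<r'<(2m-1)^{-1/p},
\]
and put \(\varphi(g,g')=r^{|g|}(r')^{|g'|}\). This positive definite
function belongs to \(\ell_p(G)\). So the tensor product of its GNS
representation with a faithful representation of \(C^*(G)\) extends to
\(C^*_{\ell_p}(G)\). Compressing to the cyclic vector shows that
\(\Theta_\varphi\) factors through \(C^*_{\ell_p}(G)\) by u.c.p.\ maps. On
the other hand, neither factor of \(\varphi\) is tempered \cite{Haa}. Thus
\(\varphi(ff')=\varphi(f)\varphi(f')\ne0\) for some \(f\in J\) and
\(f'\in J'\). By Proposition~\ref{prop:factor}, \(C^*_{\ell_p}(G)\) does
not locally embed into \(C^*(\F_\infty)\).\qed

\begin{remark}[Other groups]
Let \(\Lambda\) be a countable group containing \(G\). Suppose that the
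multiplier of a normalized positive definite function \(\varphi\) on
\(\Lambda\) lifts locally through a quotient map
\(C^*(\F_\infty)\to C^*(\Lambda)\). Composing with the conditional
expectation onto \(C^*(G)\) and applying Proposition~\ref{prop:factor}
shows that \(\varphi|_G\) satisfies (iii). We do not know whether (ii)
implies (iii) for a product of two arbitrary nonamenable groups; the case
\(\varphi=1\) is \cite[Corollary~E]{Roy3}. Our argument uses freeness both
to perturb the generators independently and in
Proposition~\ref{prop:generate}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Arv} W. Arveson, \emph{Notes on extensions of \(C^*\)-algebras},
Duke Math. J. \textbf{44} (1977), 329--355.
\bibitem{Boas} R. P. Boas, \emph{Entire functions}, Academic Press, 1954.
\bibitem{Brown} N. P. Brown, \emph{Invariant means and finite
representation theory of \(C^*\)-algebras}, Mem. Amer. Math. Soc.
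\textbf{184} (2006), no.~865.
\bibitem{BG} N. P. Brown and E. Guentner, \emph{New \(C^*\)-completions of
discrete groups and related spaces}, Bull. Lond. Math. Soc. \textbf{45}
(2013), 1181--1193.
\bibitem{CGTH} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel,
\emph{A new approach to strong convergence}, arXiv:2405.16026.
\bibitem{Dix} J. Dixmier, \emph{\(C^*\)-algebras}, North-Holland, 1977.
\bibitem{GG} O. Gabber and Z. Galil, \emph{Explicit constructions of
linear-sized superconcentrators}, J. Comput. System Sci. \textbf{22}
(1981), 407--420.
\bibitem{Haa} U. Haagerup, \emph{An example of a non nuclear
\(C^*\)-algebra, which has the metric approximation property}, Invent.
Math. \textbf{50} (1979), 279--293.
\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson, \emph{Expander graphs
and their applications}, Bull. Amer. Math. Soc. \textbf{43} (2006),
439--561.
\bibitem{Io21} A. Ioana, \emph{Almost commuting matrices and stability for
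product groups}, arXiv:2108.09589.
\bibitem{Io26} A. Ioana, \emph{Failure of the local lifting property for
\(C^*(\F_2\times\F_2)\)}, arXiv:2611.36797.
\bibitem{ISW} A. Ioana, P. Spaas and M. Wiersma, \emph{Cohomological
obstructions to lifting properties for full \(C^*\)-algebras of property
(T) groups}, Geom. Funct. Anal. \textbf{30} (2020), 1402--1438.
\bibitem{JP} M. Junge and G. Pisier, \emph{Bilinear forms on exact operator
spaces and \(B(H)\otimes B(H)\)}, Geom. Funct. Anal. \textbf{5} (1995),
329--363.
\bibitem{Kes} H. Kesten, \emph{Symmetric random walks on groups}, Trans.
Amer. Math. Soc. \textbf{92} (1959), 336--354.
\bibitem{Kir93} E. Kirchberg, \emph{On non-semisplit extensions, tensor
products and exactness of group \(C^*\)-algebras}, Invent. Math.
\textbf{112} (1993), 449--489.
\bibitem{Kir94} E. Kirchberg, \emph{Commutants of unitaries in UHF algebras
and functorial properties of exactness}, J. Reine Angew. Math.
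\textbf{452} (1994), 39--77.
\bibitem{Ma} Ma Yicen, \emph{Failure of the local lifting property for the
product of two free groups}, arXiv:2612.03988.
\bibitem{MdlS} M. Magee and M. de la Salle, \emph{Strong asymptotic
freeness of Haar unitaries in quasi-exponential dimensional
representations}, arXiv:2409.03626.
\bibitem{MR} T. Mei and \'E. Ricard, \emph{Free Hilbert transforms}, Duke
Math. J. \textbf{166} (2017), 2153--2182.
\bibitem{Oz04} N. Ozawa, \emph{About the QWEP conjecture}, Internat. J.
Math. \textbf{15} (2004), 501--530.
\bibitem{Oz13} N. Ozawa, \emph{Tsirelson's problem and asymptotically
commuting unitary matrices}, J. Math. Phys. \textbf{54} (2013), 032202.
\bibitem{Roy1} J. Roydor, \emph{\(C^*(\F_2\times\F_2)\) fails the local
lifting property}, arXiv:2611.31147.
\bibitem{Roy2} J. Roydor, \emph{On local embeddability into
\(C^*(\F_\infty)\)}, arXiv:2611.32364.
\bibitem{Roy3} J. Roydor, \emph{Von Neumann--Day type theorems for
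\(C^*\)-algebras with the local lifting property}, arXiv:2612.47166.
\end{thebibliography}
\end{document}
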